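\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\bI}{\mathbf{I}}
\newcommand{\tf}{\vartheta}
\newcommand{\eps}{\varepsilon}
\newcommand{\vs}{\mathbf{s}}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\sgn}{sgn}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
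\newtheorem{remark}[theorem]{Remark}

\title{Canonical Pairings for Cluster Ensembles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Fock and Goncharov conjectured that every cluster ensemble carries convex pairings which generalize the hyperbolic length and the intersection number of measured laminations.
We construct these pairings for every quiver with a reddening sequence, and hence for higher Teichm\"uller spaces of simply laced groups.
We also show that the conjecture is false in general.
It fails whenever the quiver contains an oriented triangle whose multiplicities satisfy $m_1^2+m_2^2+m_3^2\leq m_1m_2m_3$.
\end{abstract}

\tableofcontents

\section{Introduction}

In this paper we settle the {\it canonical pairings conjecture} of Fock and Goncharov.
On a surface, a measured lamination has a length in each hyperbolic metric, and two laminations have an intersection number.
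For a general cluster ensemble $(\cA,\cX)$, positive real points take the place of metrics and real tropical points take the place of laminations.
Fock and Goncharov predicted that lengths and intersection numbers survive this generalization.
We paraphrase their conjecture for ensembles defined by quivers, which are their own Langlands duals.
The notation is explained in \S\ref{sec:Background}.

\begin{conj}[{\cite[Conjecture~4.3]{FG09}}]\label{conj:FG}
There are maps
\[
\bI:\cA(\R^t)\times\cX(\R_{>0})\to\R,\qquad
\bI':\cA(\R_{>0})\times\cX(\R^t)\to\R,\qquad
\cI:\cA(\R^t)\times\cX(\R^t)\to\R,
\]
invariant under the cluster modular group, with the following properties.
\begin{enumerate}
\item\label{it:convex} Each map is convex in each argument, in the coordinates of every seed.
\item\label{it:homog} Each map is homogeneous of degree one in each tropical argument.
\item\label{it:limit} For every seed $\vs$,
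\[
\lim_{C\to\infty}\frac{\bI(a,\exp_\vs(Cx))}{C}=\cI(a,x)=\lim_{C\to\infty}\frac{\bI'(\exp_\vs(Ca),x)}{C}.
\]
\item\label{it:normal} If the coordinates of $x$ in some seed are all non-negative, then in that seed
\[
\cI(a,x)=\sum_i a_ix_i\qquad\text{and}\qquad \bI'(A,x)=\sum_i x_i\log A_i.
\]
\end{enumerate}
\end{conj}

Item~\ref{it:normal} prescribes the length of every point of the cluster complex.
In general the cluster complex is far from dense, and one must extend the length over its complement in a way that is convex in infinitely many charts at once.
Our first result does this using the growth rates of the theta functions of \cite{GHKK}.

\begin{theorem}[Theorem~\ref{thm:Existence}]
Conjecture~\ref{conj:FG} holds for every quiver with a reddening sequence.
At integral tropical points the pairings are given by
\[
\bI(a,X)=\lim_{N\to\infty}\frac{\log\tf_{Na}(X)}{N},\qquad
\bI'(A,x)=\lim_{N\to\infty}\frac{\log\tf_{Nx}(A)}{N}.
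\]
\end{theorem}

This covers the moduli spaces of local systems that motivated the conjecture, when the group is simply laced (Corollary~\ref{cor:Teich}).
We obtain somewhat more than was asked for.
The lengths are convex along all broken lines, and not only along the straight lines of cluster charts (Proposition~\ref{prop:Jensen}).
Moreover, the convergence in Item~\ref{it:limit} comes with an error bound that is uniform over the whole positive space (Proposition~\ref{prop:Comparison}).

Next, we show that some hypothesis on the quiver is necessary.

\begin{theorem}[Theorem~\ref{thm:Failure}]
Conjecture~\ref{conj:FG} is false for every quiver in which three unfrozen vertices form an oriented triangle with multiplicities satisfying
\[
m_1^2+m_2^2+m_3^2\leq m_1m_2m_3 .
\]
\end{theorem}

The smallest counterexample is the triangle with three arrows on each side.
Together, the two theorems decide the conjecture for almost all quivers.
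Among quivers on $n$ vertices, those satisfying it have density exactly $n!/2^{\binom n2}$ (Corollary~\ref{cor:Density}).

Let us compare this with earlier work.
Fock and Goncharov constructed the pairings for $\mathrm{PGL}_2$-local systems in \cite[\S12]{FG06}, and the intersection pairing in finite type in \cite[\S5.1]{FG09}.
Later work has concentrated on the intersection pairing at integral points.
Le studied it through affine buildings \cite{Le}, Fei through generic bases \cite{Fei}, and Cao, de Saint Germain and Lu through tropical friezes \cite{CSL}.
Cheung, Magee, Mandel and Muller \cite{CMMM} proved that its two natural definitions in terms of theta functions agree.
Their theorem and the positivity theorems of \cite{GHKK} are the main inputs to our construction.
Convexity of $\log\tf$ in the positive variable was used by Ishibashi \cite{Ishibashi}, and convexity along broken lines is developed by Fr\'ias-Medina and Magee in \cite{FMM}.

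On the negative side, Gross, Hacking and Keel \cite{GHK} disproved a different conjecture of Fock and Goncharov, on canonical bases \cite[Conjecture~4.1]{FG09}, by finding cluster varieties with too few regular functions.
This does not decide Conjecture~\ref{conj:FG}, since a pairing need not come from regular functions.
Our obstruction is nevertheless a convex-geometric counterpart of theirs.
It is also related to Mandel's study of convex functions on tropicalized log Calabi--Yau surfaces \cite{Mandel}.

Finally, we point out what we do not prove.
We do not characterize all quivers that satisfy the conjecture; see Remark~\ref{rem:Three}.
Also, our existence theorem is for skew-symmetric exchange matrices; see Remark~\ref{rem:Valued}.

\section{Background}\label{sec:Background}

\subsection{Cluster ensembles and convex functions}

We follow the conventions of \cite[\S1]{FG09}.
A quiver $Q$ is a skew-symmetric integer matrix $(\eps_{ij})_{i,j\in I}$, together with a subset of the finite set $I$ whose elements are called frozen.
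Entries between two frozen vertices will play no role.
Write $[c]_+=\max(c,0)$.
Each seed $\vs$ has a matrix $\eps$, coordinates $A_i$ on $\cA$, and coordinates $X_i$ on $\cX$.
Mutation at an unfrozen vertex $k$ is given by
\[
A_kA_k'=\prod_j A_j^{[\eps_{kj}]_+}+\prod_j A_j^{[-\eps_{kj}]_+},\qquad X_k'=X_k^{-1},
\]
together with $A_i'=A_i$ and $X_i'=X_i\big(1+X_k^{-\sgn\eps_{ik}}\big)^{-\eps_{ik}}$ for $i\neq k$.
The formula $p^*X_i=\prod_jA_j^{\eps_{ij}}$ defines a map $p:\cA\to\cX$ which commutes with mutations.

These formulas are subtraction free, so $\cA$ and $\cX$ have points in any semifield.
We use $\R_{>0}$ and the tropical semifields $\Z^t\subset\R^t$, in which addition is $\max$.
A seed identifies $\cA(\R^t)$ and $\cX(\R^t)$ with $\R^I$.
The transition maps are piecewise linear homeomorphisms which preserve $\Z^I$ and commute with positive scalars.
The sum of two tropical points, on the other hand, depends on the seed.

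\begin{notation}
If $u$ is a tropical point with coordinates $(u_i)$ in the seed $\vs$, then $\exp_\vs(u)$ is the positive point with coordinates $(e^{u_i})$ in that seed.
Once a seed is fixed, we write $\langle l,u\rangle=\sum_i l_iu_i$ and $\|l\|=\sum_i|l_i|$.
\end{notation}

\begin{definition}\label{def:Convex}
A function on a tropical space is {\it convex} if it is a convex function on $\R^I$ in the coordinates of every seed.
A function on a positive space is {\it convex} if it is convex in the logarithmic coordinates of every seed.
A convex function on $\R^I$ which commutes with positive scalars is called {\it sublinear}.
\end{definition}

Here convexity has its usual meaning, so that a maximum of linear functions is convex.
The opposite sign convention is used in \cite{GHKK} and \cite{FMM}.

We will need the tropical mutation of $\cX$ explicitly.
Let $v_k=(\eps_{ki})_{i\in I}$ be the $k$-th row of the exchange matrix, and set
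\begin{equation}\label{eq:Tk}
T_k(x)=x+[x_k]_+\,v_k .
\end{equation}
Tropicalizing the formula for $X_i'$, we find $x'=L_k(T_k(x))$, where $L_k$ is the linear isomorphism with $L_k(y)_k=-y_k$ and $L_k(y)_i=y_i+[-\eps_{ki}]_+y_k$ for $i\ne k$.
So a function $\varphi$ on $\R^I$ is convex in the mutated chart if and only if $\varphi\circ T_k^{-1}$ is convex.

\subsection{Results from \texorpdfstring{\cite{GHKK} and \cite{CMMM}}{GHKK and CMMM}}

The theta functions of \cite{GHKK} are first defined on the cluster variety with principal coefficients, where they may be infinite series.

\begin{definition}
We call $Q$ {\it theta-finite} if all theta functions with principal coefficients, for both $Q$ and the opposite quiver $Q^{\op}$, are Laurent polynomials.
\end{definition}

\begin{remark}\label{rem:Reddening}
A quiver with a reddening sequence is theta-finite.
Indeed, the set of lattice points whose theta functions are Laurent polynomials contains the lattice points of the cluster complex and is closed under addition \cite[Theorem~7.5]{GHKK}.
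A reddening sequence places the negative chamber in the cluster complex, and each lattice point is the sum of a lattice point of the positive chamber and one of the negative chamber.
The same argument applies to $Q^{\op}$, for which the reversed sequence is reddening by the tropical dualities of \cite{NZ}.
\end{remark}

For a theta-finite quiver, we obtain theta functions on $\cA$ by setting the principal coefficients equal to $1$.
On $\cX$ we take the theta functions of the $\cX$-variety of $Q^{\op}$, substitute $X_i^{-1}$ for $X_i$, and change the sign of the label.
This substitution intertwines the mutations for $Q^{\op}$ with those for $Q$, and it makes the label the highest exponent, as in \cite{FG09}.
With these conventions, the facts we need read as follows.

\begin{theorem}[{\cite[Theorem~0.3 and \S7]{GHKK}}]\label{thm:GHKK}
Let $Q$ be theta-finite.
There are functions $\tf_x$ on $\cA$, for $x\in\cX(\Z^t)$, and $\tf_a$ on $\cX$, for $a\in\cA(\Z^t)$.
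Both families are equivariant under the cluster modular group, and in every seed they satisfy the following.
\begin{enumerate}
\item[(a)] We have $\tf_x=A^x\,F_x$ and $\tf_a=X^a\,G_a$.
Here $F_x$ is a polynomial in the $p^*X_k$ and $G_a$ is a polynomial in the $X_k^{-1}$, with $k$ unfrozen.
Both have constant term $1$ and non-negative integer coefficients.
\item[(b)] If $x_k\geq0$ for all unfrozen $k$, then $F_x=1$. If $p(a)_k\leq0$ for all unfrozen $k$, then $G_a=1$.
\item[(c)] Within each family, $\tf_l\,\tf_{l'}=\sum_r\alpha_{l,l'}^r\tf_r$ is a finite sum with non-negative integer coefficients.
Moreover $\alpha_{l,l'}^{l+l'}\geq1$, where $l+l'$ is computed in the given seed.
\end{enumerate}
\end{theorem}

The last inequality in (c) comes from the pair of broken lines that do not bend.

For a Laurent polynomial $f$ with positive coefficients, let $f^t(u)$ be the maximum of $\langle m,u\rangle$ over the exponents $m$ of $f$.
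This is the value of $f$ in the semifield $\R^t$.
So $\tf_x^t$ and $\tf_a^t$ are functions on $\cA(\R^t)$ and $\cX(\R^t)$ which do not depend on a seed.

\begin{theorem}[{\cite[Theorem~1.1(2)]{CMMM}}, ``Theta Reciprocity'']\label{thm:Reciprocity}
Let $Q$ be theta-finite.
Then $\tf_x^t(a)=\tf_a^t(x)$ for all $a\in\cA(\Z^t)$ and $x\in\cX(\Z^t)$.
\end{theorem}

In \cite{CMMM} this is stated with minima in place of maxima, and whenever both sides are finite.
The sign changes above convert one form into the other, and finiteness holds by our assumption on $Q$.

\section{Lengths of tropical points}\label{sec:Lengths}

Throughout \S\ref{sec:Lengths} and \S\ref{sec:Intersection}, the quiver $Q$ is theta-finite.
The two length pairings are constructed in the same way, so we treat them together.

\begin{notation}
We let $(L,Y)$ stand for either $(\cX,\cA)$ or $(\cA,\cX)$.
Thus each $l\in L(\Z^t)$ labels a theta function $\tf_l$ on $Y$.
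\end{notation}

\begin{lemma}\label{lem:Hypotheses}
Fix a seed $\vs$, and let $f:\Z^I\times\R^I\to\R$ be either of the functions
\[
f(l,u)=\log\tf_l(\exp_\vs u),\qquad f(l,u)=\tf_l^t(u).
\]
Then $f(l,u)\geq\langle l,u\rangle$, the function $f(l,\cdot)$ is convex, and $f(l+l',u)\leq f(l,u)+f(l',u)$.
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:GHKK}(a), $\tf_l$ has non-negative integer coefficients and $l$ is one of its exponents.
This gives the lower bound.
It also shows that $f(l,\cdot)$ is either the logarithm of a sum of exponentials of linear functions, or a maximum of linear functions.
Both are convex.

By Theorem~\ref{thm:GHKK}(a) and (c), the Laurent polynomial $\tf_l\tf_{l'}-\tf_{l+l'}$ has non-negative coefficients.
So $\tf_{l+l'}\leq\tf_l\tf_{l'}$ at positive points, and every exponent of $\tf_{l+l'}$ is the sum of an exponent of $\tf_l$ and an exponent of $\tf_{l'}$.
This gives the last inequality in both cases.
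\end{proof}

\begin{lemma}\label{lem:Extension}
Let $f:\Z^I\times\R^I\to\R$ have the three properties in Lemma~\ref{lem:Hypotheses}.
Then there is a unique continuous function $\bar f:\R^I\times\R^I\to\R$ which is sublinear in the first variable and satisfies
\begin{equation}\label{eq:Fekete}
\bar f(l,u)=\lim_{N\to\infty}\frac{f(Nl,u)}{N}\qquad\text{for all }l\in\Z^I.
\end{equation}
It is convex in the second variable, and $\bar f(l,u)\leq K(u)\|l\|$, where $K(u)=\max_{i,\pm}f(\pm e_i,u)$.
\end{lemma}

\begin{proof}
Fix $u$.
For $l\in\Z^I$ the sequence $f(Nl,u)$ is subadditive and bounded below by $N\langle l,u\rangle$.
By Fekete's lemma, the limit \eqref{eq:Fekete} exists, is finite, and is at most $f(l,u)$.
The limit is subadditive in $l$ and commutes with multiplication by non-negative integers.
It therefore extends uniquely to a subadditive function on $\Q^I$ which commutes with non-negative rational scalars.

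Writing $l$ as a non-negative combination of the vectors $\pm e_i$, we get $\bar f(l,u)\leq K(u)\|l\|$.
Subadditivity then gives
\begin{equation}\label{eq:Lipschitz}
|\bar f(l,u)-\bar f(l',u)|\leq K(u)\,\|l-l'\|
\end{equation}
for rational $l$ and $l'$.
So $\bar f(\cdot,u)$ has a unique continuous extension to $\R^I$.
The extension is sublinear and satisfies the same two bounds.

A pointwise limit of convex functions is convex.
Hence $\bar f(l,\cdot)$ is convex, first for rational $l$ and then for all $l$.
In particular it is continuous.
Since $K$ is also continuous, \eqref{eq:Lipschitz} shows that $\bar f$ is jointly continuous.
\end{proof}

\begin{prop}\label{prop:Length}
There is a unique continuous function $\len:L(\R^t)\times Y(\R_{>0})\to\R$ which is homogeneous in the first argument and satisfies
\[
\len(l,y)=\lim_{N\to\infty}\frac{\log\tf_{Nl}(y)}{N}\qquad\text{for all }l\in L(\Z^t).
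\]
It is convex in each argument and invariant under the cluster modular group.
\end{prop}

\begin{proof}
Uniqueness holds because rational points are dense in $L(\R^t)$.
For each seed $\vs$, Lemmas~\ref{lem:Hypotheses} and~\ref{lem:Extension} give a function with the defining properties which is convex in each argument in the coordinates of $\vs$.
The defining properties make no reference to a seed.
So, by uniqueness, all seeds give the same function, and this function is convex in every chart.
Invariance follows from uniqueness and the equivariance of theta functions.
\end{proof}

\begin{example}
Take two vertices with $\eps_{12}=2$, and let $x=(1,-1)$.
Then $\tf_x=(A_1^2+A_2^2+1)/A_1A_2$, and the $\tf_{Nx}$ are Chebyshev polynomials in $\tf_x$ (see \cite[\S1]{CMMM}).
Writing $\tf_x(A)=2\cosh\tau$ with $\tau>0$, we have $\tf_{Nx}(A)=2\cosh N\tau$, and so $\len(x,A)=\tau$.
This is half the hyperbolic length of the core curve of the corresponding annulus.
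Note that $\log\tf_x(A)$ itself is strictly larger.
\end{example}

So far we have used only the term $\tf_{l+l'}$ of a product $\tf_l\tf_{l'}$.
The other terms give a stronger form of convexity.

\begin{prop}\label{prop:Jensen}
If $\tf_r$ occurs in the product $\tf_{l_1}\cdots\tf_{l_d}$, then for all $y\in Y(\R_{>0})$,
\[
\len(r,y)\leq\len(l_1,y)+\dots+\len(l_d,y).
\]
\end{prop}

\begin{proof}
Since the structure constants are non-negative, induction reduces the claim to $d=2$.
Rescaling broken lines shows that $\alpha_{l_1,l_2}^r\neq0$ implies $\alpha_{Nl_1,Nl_2}^{Nr}\neq0$ for all positive integers $N$ \cite[Lemma~18]{FMM}.
Then $\tf_{Nr}(y)\leq\tf_{Nl_1}(y)\,\tf_{Nl_2}(y)$.
Take logarithms, divide by $N$, and let $N\to\infty$.
\end{proof}

By homogeneity, Proposition~\ref{prop:Jensen} says that $-\len(\cdot,y)$ satisfies the broken line Jensen inequality.
This is the inequality that characterizes convexity along broken lines in \cite[Proposition~35, Remark~36]{FMM}.

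\section{The intersection pairing}\label{sec:Intersection}

We now construct $\cI$ and show that it is the tropical limit of both length pairings.

\begin{prop}\label{prop:Intersection}
There is a unique continuous function $\cI:\cA(\R^t)\times\cX(\R^t)\to\R$ which is homogeneous in each argument and satisfies
\[
\cI(a,x)=\tf_x^t(a)=\tf_a^t(x)
\]
at pairs of integral points.
It is convex in each argument and invariant under the cluster modular group.
In any seed, it is the function $\bar f$ attached to $f(l,u)=\tf_l^t(u)$, for either choice of $(L,Y)$.
\end{prop}

\begin{proof}
Uniqueness again follows from density of rational points.
Fix a seed and a choice of $(L,Y)$, and apply Lemma~\ref{lem:Extension} to $f(l,u)=\tf^t_l(u)$.
The resulting function $\bar f$ is continuous, convex in each variable, and homogeneous in $l$.
It is homogeneous in $u$ because each $\tf_l^t$ is.
If $l$ and $u$ are integral, then Theorem~\ref{thm:Reciprocity} gives
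\[
\tf^t_{Nl}(u)=\tf^t_u(Nl)=N\,\tf^t_u(l),
\]
and so $\bar f(l,u)=\tf_u^t(l)=\tf_l^t(u)$.
Thus $\bar f$ has the defining properties of $\cI$.
By uniqueness it depends neither on the seed nor on $(L,Y)$.
Convexity and invariance follow as in Proposition~\ref{prop:Length}.
\end{proof}

Below we write $\cI(l,u)$ for the pairing of $l\in L(\R^t)$ and $u\in Y(\R^t)$, in whichever order is required.

\begin{prop}\label{prop:Comparison}
For every seed $\vs$ there is a constant $K_\vs$ such that
\[
0\leq\len(l,\exp_\vs u)-\cI(l,u)\leq K_\vs\|l\|
\]
for all $l\in L(\R^t)$ and $u\in Y(\R^t)$.
\end{prop}

\begin{proof}
Let $l$ be integral.
The non-zero coefficients of $\tf_{Nl}$ are at least $1$, and their sum is $\tf_{Nl}(\exp_\vs0)$.
Therefore
\[
\tf^t_{Nl}(u)\leq\log\tf_{Nl}(\exp_\vs u)\leq\tf^t_{Nl}(u)+\log\tf_{Nl}(\exp_\vs0).
\]
Dividing by $N$ and using Propositions~\ref{prop:Length} and~\ref{prop:Intersection}, we find
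\[
\cI(l,u)\leq\len(l,\exp_\vs u)\leq\cI(l,u)+\len(l,\exp_\vs0).
\]
This extends to real $l$ by homogeneity and continuity.
By Lemma~\ref{lem:Extension}, the last term is at most $K_\vs\|l\|$ for a constant $K_\vs$.
\end{proof}

Putting these propositions together, we obtain our first main result.

\begin{theorem}\label{thm:Existence}
Let $Q$ be a theta-finite quiver, for instance a quiver with a reddening sequence.
Then Conjecture~\ref{conj:FG} holds with
\[
\bI(a,X)=\len(a,X),\qquad\bI'(A,x)=\len(x,A),
\]
and the pairing $\cI$ of Proposition~\ref{prop:Intersection}.
All three pairings are jointly continuous, and $\cI$ is integral at integral points.
Furthermore, in every seed:
\begin{enumerate}
\item[(i)] if $x_k\geq0$ for all unfrozen $k$, then $\cI(a,x)=\langle a,x\rangle$ and $\bI'(A,x)=\sum_ix_i\log A_i$;
\item[(ii)] if $p(a)_k\leq0$ for all unfrozen $k$, then $\cI(a,x)=\langle a,x\rangle$ and $\bI(a,X)=\sum_ia_i\log X_i$.
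\end{enumerate}
\end{theorem}

\begin{proof}
Invariance, continuity, integrality, and Items~\ref{it:convex} and~\ref{it:homog} are contained in Propositions~\ref{prop:Length} and~\ref{prop:Intersection}.
For Item~\ref{it:limit}, apply Proposition~\ref{prop:Comparison} to $Cu$ and divide by $C$:
\[
0\leq\frac{\len(l,\exp_\vs(Cu))}{C}-\cI(l,u)\leq\frac{K_\vs\|l\|}{C}.
\]
If $x$ is integral and lies in the cone described in (i), then $\tf_{Nx}=A^{Nx}$ for all $N$ by Theorem~\ref{thm:GHKK}(b).
This gives both formulas in (i) at such $x$.
The cone is rational polyhedral, so the formulas extend to all of it by homogeneity and continuity.
The proof of (ii) is the same, and (i) implies Item~\ref{it:normal}.
\end{proof}

Goncharov and Shen \cite{GS} proved that the Donaldson--Thomas transformation of the moduli space of $G$-local systems on an admissible marked surface is a cluster transformation, apart from the case of type $A_1$ on a once-punctured closed surface.
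Equivalently, the associated quivers have reddening sequences.
Hence:

\begin{cor}\label{cor:Teich}
Let $G$ be a simply laced simple group and $S$ a marked surface which is admissible in the sense of \cite{GS}.
If $G$ has type $A_1$, assume that $S$ is not a once-punctured closed surface.
Then Conjecture~\ref{conj:FG} holds for the cluster ensemble of $G$-local systems on $S$.
\end{cor}

\begin{remark}
In finite type, Fock and Goncharov define $\cI(a,x)$ as the maximum of $\langle a,x\rangle$ over all seeds \cite[\S5.1]{FG09}.
Our pairing is at least $\langle a,x\rangle$ in every seed, by Lemma~\ref{lem:Hypotheses}.
By (i), it therefore agrees with this maximum on the cluster complex, which is the whole space in finite type.

Outside the cluster complex the two can differ.
Take $\eps_{12}=3$, $a=(1,1)$ and $x=p(a)=(3,-3)$.
Since $p$ commutes with mutations and $\eps$ is skew-symmetric, $\langle a,x\rangle=0$ in every seed.
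On the other hand, $\tf_x=A_1^3A_2^{-3}F(A_2^3,A_1^{-3})$ with $F(0,0)=1$.
Regularity after mutation at $2$ makes the coefficient of $A_2^{-3}$ divisible by $(1+A_1^3)^3$.
So $A_1^{3-3d}$ occurs in $\tf_x$ for some $d\geq3$.
Regularity after mutation at $1$ makes its coefficient divisible by $(1+A_2^3)^{3d-3}$.
Thus $\tf_x$ has an exponent $(3-3d,\,3j-3)$ with $j\geq3d-3$, and $\cI(a,x)\geq6d-9\geq9$.
\end{remark}

\begin{remark}\label{rem:Valued}
In the proof of Theorem~\ref{thm:Existence}, skew-symmetry is needed only for Theorem~\ref{thm:Reciprocity}.
For a skew-symmetrizable seed, the same argument gives both length pairings between Langlands dual spaces, each with its own tropical limit.
The two limits agree as soon as theta reciprocity holds for the Langlands dual pair.
This is proved in \cite{CMMM} under an integrality assumption on the exchange matrix.
\end{remark}

\section{Convex functions on oriented triangles}\label{sec:Triangles}

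We turn to the counterexamples.
Theta functions play no role in this section.

\subsection{Rigidity of convex functions}

Consider the oriented triangle with $\eps_{23}=m_1$, $\eps_{31}=m_2$ and $\eps_{12}=m_3$, where the $m_k$ are positive integers.
Indices are taken modulo $3$.
The rows of the exchange matrix are
\[
v_1=(0,m_3,-m_2),\qquad v_2=(-m_3,0,m_1),\qquad v_3=(m_2,-m_1,0).
\]
They span the plane $H$ on which the linear function $\kappa(x)=m_1x_1+m_2x_2+m_3x_3$ vanishes, and
\begin{equation}\label{eq:Relation}
m_1v_1+m_2v_2+m_3v_3=0 .
\end{equation}
In particular, every vector of $H$ is a non-negative combination of the $v_k$.

\begin{notation}
We write $M=m_1m_2m_3$ and $\Sigma=m_1^2+m_2^2+m_3^2$.
For a function $\varphi$ on $\R^3$, we set $\varphi_k=\varphi\circ T_k^{-1}$, with $T_k$ as in \eqref{eq:Tk}.
\end{notation}

The $k$-th coordinates of $v_k$, $v_{k+1}$ and $v_{k+2}$ are $0$, $-m_{k+2}$ and $m_{k+1}$.
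So $T_k$ fixes $v_k$, is the identity near $v_{k+1}$, and sends $v_{k+2}$ to $v_{k+2}+m_{k+1}v_k$.
With \eqref{eq:Relation}, this gives
\begin{equation}\label{eq:Straight}
m_{k+1}\,T_k(v_{k+1})+m_{k+2}\,T_k(v_{k+2})=\Big(\frac{M}{m_k}-m_k\Big)v_k .
\end{equation}

We record an elementary fact that we will use several times.

\begin{lemma}\label{lem:Local}
Let $\psi$ be a convex function on a real vector space and $\ell$ a linear function.
If $\ell(y)=\psi(y)$ and $\ell\leq\psi$ near $y$, then $\ell\leq\psi$ everywhere.
\end{lemma}

\begin{proof}
The convex function $\psi-\ell$ has a local minimum at $y$, and so a global one.
\end{proof}

\begin{prop}\label{prop:Rigidity}
Suppose $\Sigma\leq M$.
Let $\varphi:\R^3\to\R$ be sublinear, and assume that $\varphi_1$, $\varphi_2$ and $\varphi_3$ are convex.
Then $\varphi(x+h)=\varphi(x)$ for all $x\in\R^3$ and $h\in H$.
\end{prop}

\begin{proof}
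Each $\varphi_k$ is sublinear, since $T_k$ commutes with positive scalars.
Put $c_k=\varphi(v_k)$ and $S=m_1c_1+m_2c_2+m_3c_3$.
By \eqref{eq:Relation} and sublinearity, $S\geq0$.
As $M\geq\Sigma>m_k^2$, the coefficient on the right of \eqref{eq:Straight} is positive.
Applying $\varphi_k$ to \eqref{eq:Straight}, we get
\begin{equation}\label{eq:Three}
m_{k+1}c_{k+1}+m_{k+2}c_{k+2}\geq\Big(\frac{M}{m_k}-m_k\Big)c_k,
\qquad\text{that is,}\qquad m_kS\geq Mc_k .
\end{equation}

First, suppose $S=0$.
Then \eqref{eq:Three} gives $c_k\leq0$ for all $k$, so $\varphi\leq0$ on $H$.
For $h\in H$ we obtain $\varphi(x+h)\leq\varphi(x)+\varphi(h)\leq\varphi(x)$.
The opposite inequality follows on replacing $(x,h)$ by $(x+h,-h)$.
This proves the claim when $S=0$.

Now suppose $S>0$. We will reach a contradiction.
Multiplying the last inequality in \eqref{eq:Three} by $m_k$ and summing over $k$ gives $\Sigma S\geq MS$.
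Hence $\Sigma=M$, and equality holds in \eqref{eq:Three} for every $k$.
In particular,
\begin{equation}\label{eq:ck}
c_k=\frac{S}{M}\,m_k .
\end{equation}

We claim that for any linear function $\ell$,
\begin{equation}\label{eq:Touch}
\ell\leq\varphi_k\ \text{ and }\ \ell(v_k)=c_k
\quad\Longrightarrow\quad
\ell(v_{k+1})=c_{k+1}\ \text{ and }\ \ell(T_k(v_{k+2}))=c_{k+2}.
\end{equation}
Indeed, for $j=k+1$ and $j=k+2$ we have $\ell(T_k(v_j))\leq\varphi_k(T_k(v_j))=c_j$.
By \eqref{eq:Straight} and equality in \eqref{eq:Three}, the sum of these two inequalities with the positive weights $m_j$ is an equality.
So both are equalities.

Let $\mathcal F_k$ be the set of linear functions $\ell$ such that
\[
\ell\leq\varphi,\qquad\ell(v_k)=c_k,\qquad\ell(v_{k+1})=c_{k+1}.
\]
This set is non-empty.
To see this, choose a linear function $\ell\leq\varphi_k$ with $\ell(v_k)=\varphi_k(v_k)=c_k$, which exists because $\varphi_k$ is sublinear.
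By \eqref{eq:Touch}, $\ell(v_{k+1})=c_{k+1}$.
Since $\varphi=\varphi_k$ near $v_{k+1}$, Lemma~\ref{lem:Local} gives $\ell\leq\varphi$.

Next, let $\ell\in\mathcal F_k$ be arbitrary, and define $\ell'(x)=\ell(x)+c_kx_k$.
We show that $\ell'\in\mathcal F_{k+2}$.
Lemma~\ref{lem:Local}, applied to $\varphi_k$ at $v_{k+1}$, gives $\ell\leq\varphi_k$.
On the half-space $x_k\geq0$ we therefore have
\[
\ell'(x)=\ell(x+x_kv_k)=\ell(T_k(x))\leq\varphi_k(T_k(x))=\varphi(x).
\]
By \eqref{eq:Touch}, equality holds at $v_{k+2}$, which is an interior point of this half-space.
So $\ell'\leq\varphi$ everywhere, by Lemma~\ref{lem:Local}.
Finally, $\ell'(v_k)=\ell(v_k)=c_k$.
Thus $\ell'\in\mathcal F_{k+2}$.

Applying this step three times takes us from $\mathcal F_1$ to $\mathcal F_3$, then to $\mathcal F_2$, and back to $\mathcal F_1$.
By \eqref{eq:ck}, the effect is to add $c_1x_1+c_2x_2+c_3x_3=(S/M)\kappa$.
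So for $\ell\in\mathcal F_1$ we have $\ell+N(S/M)\kappa\leq\varphi$ for every positive integer $N$.
This is impossible at the point $(1,1,1)$, where $\kappa$ is positive.
\end{proof}

\subsection{Failure of the conjecture}

To pass from the triangle to a larger quiver, we minimize over the remaining coordinates.

\begin{theorem}\label{thm:Failure}
Suppose that in some seed three unfrozen vertices form an oriented triangle with $m_1^2+m_2^2+m_3^2\leq m_1m_2m_3$.
Then there is no map $\cI$, and no map $\bI'$, which is convex and homogeneous in its $\cX(\R^t)$ argument and satisfies Item~\ref{it:normal} of Conjecture~\ref{conj:FG}.
In particular, Conjecture~\ref{conj:FG} is false for such a quiver.
\end{theorem}

\begin{proof}
Work in the given seed, label the triangle $1,2,3$ as above, and let $a=(1,0,\dots,0)$.
Suppose one of the two maps exists, and let $\Phi$ be $\cI(a,\cdot)$ or $\bI'(\exp_\vs a,\cdot)$ accordingly.
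Then $\Phi$ is sublinear in every chart, and $\Phi(x)=x_1$ on the positive orthant.
By Lemma~\ref{lem:Local}, $\Phi(x)\geq x_1$ for all $x$.

Let $\pi:\R^I\to\R^3$ be the projection to the first three coordinates, and define
\[
\varphi(\xi)=\inf\{\Phi(x):\pi(x)=\xi\}.
\]
Since $\varphi(\xi)\geq\xi_1$, this function is finite.
It is sublinear because $\Phi$ is, and $\varphi(\xi)=\xi_1$ on the positive orthant of $\R^3$.

For $k\in\{1,2,3\}$, write $\widetilde T_k$ for the map \eqref{eq:Tk} on $\R^I$ and $T_k$ for the corresponding map on $\R^3$.
Both are bijections, and $\pi\circ\widetilde T_k=T_k\circ\pi$.
Hence
\[
\varphi_k(\xi)=\inf\{\Phi(\widetilde T_k^{-1}(x)):\pi(x)=\xi\}.
\]
The function $\Phi\circ\widetilde T_k^{-1}$ is convex, so $\varphi_k$ is convex too.
By Proposition~\ref{prop:Rigidity}, $\varphi$ is invariant under translation by multiples of $v_3$.
But for small $\tau>0$ the point $(1,1,1)+\tau v_3$ lies in the positive orthant, and there $\varphi$ takes the value $1+\tau m_2\neq1$.
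This is a contradiction.
\end{proof}

Observe that the proof uses only one seed and three of its neighbours.
It needs neither invariance under the cluster modular group nor any regularity in the $\cA$ argument.

Theorems~\ref{thm:Existence} and~\ref{thm:Failure} together decide the conjecture for a set of quivers of density one.

\begin{cor}\label{cor:Density}
Fix $n$, and choose a quiver on $n$ unfrozen vertices by taking the entries $\eps_{ij}$ with $i<j$ independently and uniformly from the integers in $[-R,R]$.
As $R\to\infty$, with probability tending to one, Conjecture~\ref{conj:FG} holds if and only if the quiver is acyclic.
The probability that it holds tends to $n!/2^{\binom n2}$.
\end{cor}

\begin{proof}
With probability tending to one, $|\eps_{ij}|\geq R^{3/4}$ for all $i\neq j$.
Condition on this event, and let $R\geq81$.
The signs of the $\eps_{ij}$ then form a uniformly random tournament.
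If the tournament is acyclic, the quiver has a maximal green sequence \cite{BDP}, and Theorem~\ref{thm:Existence} applies.
Otherwise the tournament contains an oriented triangle.
Its multiplicities satisfy $\Sigma\leq3R^2\leq R^{9/4}\leq M$, so Theorem~\ref{thm:Failure} applies.
Exactly $n!$ of the $2^{\binom n2}$ tournaments are acyclic.
\end{proof}

\begin{remark}\label{rem:Three}
By the classification in \cite{BBH}, a quiver on three vertices is mutation equivalent to an acyclic quiver, to an oriented triangle with $\Sigma\leq M$, or to an oriented triangle with multiplicities $(2,m,m)$ for some $m\geq2$.
The conjecture holds in the first case and fails in the second.
In the third case, $m=2$ gives the once-punctured torus, which is among the surfaces treated in \cite[\S12]{FG06}.
We do not know whether the conjecture holds when $m\geq3$.
\end{remark}

\end{document}
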